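\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{introtheorem}{Theorem}
\renewcommand\theintrotheorem{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\kk{\Bbbk}
\newcommand\unit{\mathbf 1}
\newcommand\Ga{\mathbb G_a}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cI{\mathcal I}
\newcommand\cJ{\mathcal J}
\newcommand\cO{\mathcal O}
\newcommand\cT{\mathcal T}
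\DeclareMathOperator\Ver{Ver}
\DeclareMathOperator\Rep{Rep}
\DeclareMathOperator\Tilt{Tilt}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\FPdim{FPdim}
\DeclareMathOperator\len{len}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\im{im}
\DeclareMathOperator\cone{cone}
\DeclareMathOperator\id{id}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\tr{tr}

\title{Existence of the PI-exponent in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every associative PI-algebra over a field of positive characteristic has a PI-exponent. In characteristic zero this was conjectured by Amitsur and proved by Giambruno and Zaicev. We identify the exponent with the Frobenius--Perron dimension of a semisimple algebra in a higher Verlinde category, so it is a real cyclotomic integer. That algebra is constructed from the Steinberg splitting theorem of Coulembier and Flake. The other main ingredient is a bound on codimensions which needs no knowledge of decomposition numbers.
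\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be a field and let $A\ne0$ be an associative $\kk$-algebra, not necessarily unital, which satisfies a non-trivial polynomial identity. Its $n$-th \emph{codimension} $c_n(A)$ is the dimension of the space $P_n$ of multilinear polynomials in $n$ non-commuting variables, modulo the identities of $A$. Regev \cite{Re} showed that $c_n(A)$ is exponentially bounded. The basic problem on this sequence is to find its rate of growth.

\begin{conjecture}[Amitsur]\label{conj}
If $\kk$ has characteristic zero, then $\exp(A):=\lim_{n\to\infty} c_n(A)^{1/n}$ exists and is an integer.
\end{conjecture}

This was proved by Giambruno and Zaicev \cite{GZ1,GZ2}. They use Kemer's theory to replace $A$ by the Grassmann envelope of a finite-dimensional superalgebra. The character theory of $S_n$ then shows that $\exp(A)$ is the dimension of a certain semisimple subsuperalgebra.

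Neither tool is available in characteristic $p>0$, where there are also varieties with no counterpart in characteristic zero \cite{Ra,Ke2}. The existence of the limit is not a formal matter, since it fails for non-associative algebras \cite{RZ}. To our knowledge, the following has remained open for every $p$.

\begin{question}\label{question}
Does $\exp(A)$ exist for every associative PI-algebra in characteristic $p$? If so, what does it measure?
\end{question}

In the theory of tensor categories, the characteristic $p$ substitutes for super vector spaces are the higher Verlinde categories $\Ver_{p^s}$ of \cite{BEO,Co}. Coulembier and Flake \cite{CF2} recently proved that every finite symmetric tensor category fibres over one of them. Their key step is a splitting theorem for tensor products with Steinberg modules, which produces monoidal functors from modular representations to $\Ver_{p^s}$. We use it to answer Question~\ref{question}. In the statement, \emph{subordinate} is an explicit condition on identities (Definition~\ref{def:sub}), which replaces the admissible subalgebras of \cite{GZ1,GZ2}.

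\begin{introtheorem}[Theorem~\ref{thm:main}]\label{thm:A}
Let $A$ be an associative PI-algebra over a field of characteristic $p>0$. Then $\exp(A)$ exists. It is the largest Frobenius--Perron dimension of a semisimple algebra subordinate to $A$ in a higher Verlinde category. In particular, $\exp(A)\in\mathbb Z[2\cos(\pi/p^s)]$ for some $s\ge1$.
\end{introtheorem}

No finite generation, finite basis or representability hypothesis is imposed on $A$. The theorem concerns the exponential rate only. We obtain neither finer asymptotics nor an effective bound on $s$.

The proof has three parts. If $\gamma=\limsup c_n(A)^{1/n}$, then $A$ has non-identities which alternate, arbitrarily often, in $\lceil\gamma^m\rceil$ blocks of $m$ variables (\S\ref{sec:upper}). A Nullstellensatz, deduced from Steinberg splitting in Section~\ref{sec:St}, turns these into a semisimple algebra $S$ with $\FPdim S\ge\gamma$. Finally, any such $S$ forces $\liminf c_n(A)^{1/n}\ge\FPdim S$ (\S\ref{sec:lower}).

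\subsection*{Earlier work}
The functors in \S\ref{sec:theta} are those of \cite{CF1,CF2}; Sherman \cite{Sh} constructs them for all finite subgroup schemes of $\Ga$. The Steenrod operation argument in Proposition~\ref{prop:minimal} goes back to Serre \cite{Se}, and to \cite{SFB,Be} for group schemes. Our use of tensor nilpotence follows Balmer \cite{Ba}, and Lemma~\ref{lem:form} uses Amitsur's cardinality trick. Absorbing traces into alternating variables is due to Razmyslov \cite{Ra} and Zubrilin \cite{Zu}. Measuring growth in a tensor category by antisymmetrisers comes from \cite{CEO}. The simple algebras in $\Ver_p$ are listed in \cite{Et}.

\section{Preliminaries}

From now on $\kk$ has characteristic $p>0$. Codimensions do not change under extension of scalars, so \emph{we assume that $\kk$ is algebraically closed and uncountable}. Algebras are associative and need not have a unit. Simple algebras are unital, and a \emph{semisimple} algebra is a finite, possibly empty, product of simple ones.

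\subsection{Identities with several outputs}

Let $\cB$ be the linear symmetric monoidal category with objects $n\in\mathbb N$ in which $\cB(n,r)$ has the following basis: the $r$-tuples of non-empty words that together contain each of $x_1,\dots,x_n$ exactly once. Composition is substitution. Thus $P_n=\cB(n,1)$ and $\kk S_n=\cB(n,n)$. An algebra $X$ in a linear symmetric monoidal category is the same as a linear symmetric monoidal functor $\phi\mapsto\phi(X)$ on $\cB$.

\begin{definition}\label{def:sub}
Let $\cI_A$ consist of all $\phi\in\cB(n,r)$ such that $\psi\circ(\phi\otimes\id_c)$ is an identity of $A$ for all $c\ge0$ and $\psi\in P_{r+c}$. An algebra $X$ in $\Ver_{p^s}$, over an algebraically closed extension of $\kk$, is \emph{subordinate} to $A$ if $\phi(X)=0$ for all $\phi\in\cI_A$.
\end{definition}

Clearly $\cI_A$ is a tensor ideal, and quotients of subordinate algebras are subordinate.

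Let $a_d\in\kk S_d$ be the antisymmetriser. Kemer \cite{Ke1} proved that $A$ satisfies all multilinear identities of some matrix algebra. Hence
\begin{equation}\label{eq:Kemer}
a_{d_0+1}\in\cI_A\quad\text{for some }d_0.
\end{equation}

\subsection{Antisymmetrisers and traces}

For an object $Y$, let $\ad(Y)$ be the largest $d$ such that $a_d$ is non-zero on $Y^{\otimes d}$. Let $V$ be the natural module of $GL_d$, and let $\cT_d\subset\Rep GL_d$ be the full subcategory of direct sums of modules $V^{\otimes a}\otimes V^{*\otimes b}$. These are tilting modules. In every characteristic \cite{DP},
\begin{equation}\label{eq:SW}
\End_{GL_d}(V^{\otimes n})=\kk S_n/(a_{d+1}).
\end{equation}

Suppose that $Y$ is rigid and $\ad(Y)\le d$. Let $\phi\colon Z\otimes Y\to Y$ be a morphism, and write $\phi_i$ for $\phi$ acting on the $i$-th factor of $Y^{\otimes d}$. Compose $a_{d+1}=0$ with $\phi$ in the last factor and take the partial trace over that factor. This gives
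\begin{equation}\label{eq:trace}
a_d\circ\sum_{i=1}^d\phi_i=\Tr(\phi)\otimes a_d .
\end{equation}

\begin{lemma}\label{lem:hull}
Let $Y$ be an object of a linear symmetric monoidal category $\mathcal C$ with $\ad(Y)\le d$, where $d\ge1$. There are linear symmetric monoidal functors $\mathcal C\to\cA\leftarrow\cT_d$ which send $Y$ and $V$ to the same object. A morphism $g$ of $\mathcal C$ vanishes in $\cA$ if and only if $g\otimes a_d^{\otimes e}=0$ for some $e$.
\end{lemma}

\begin{proof}
Let $\mathrm{Im}\,\mathcal C$ be the category of formal images. Its objects are the morphisms of $\mathcal C$. A morphism from $\alpha\colon X\to X'$ to $\beta\colon Z\to Z'$ is a map $X\to Z'$ that factors through $\alpha$ and through $\beta$. This category is symmetric monoidal, depends functorially on $\mathcal C$, and contains $\mathcal C$ as a full subcategory.

Let $\mathcal V\subset\cT_d$ be the full subcategory on the $V^{\otimes n}$. By \eqref{eq:SW}, there is a functor $\mathcal V\to\mathcal C$ with $V\mapsto Y$. Taking actual images is a faithful functor $\mathrm{Im}\,\mathcal V\to\Rep GL_d$ which sends $D:=a_d$ to the determinant. So the symmetry of $D\otimes D$ is the identity. We may therefore invert $D$ in both $\mathrm{Im}\,\mathcal V$ and $\mathrm{Im}\,\mathcal C$, taking as morphism spaces the colimits along $-\otimes D$; see \cite[\S4]{Vo}. Let $\cA$ be the additive envelope of $(\mathrm{Im}\,\mathcal C)[D^{-1}]$. It has the asserted kernel.

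The exterior product $\Lambda^{d-1}V\otimes V\to\Lambda^dV$ and coproduct $\Lambda^dV\to V\otimes\Lambda^{d-1}V$ both come from $\mathrm{Im}\,\mathcal V$, where they are represented by $a_d$. By faithfulness, they make $V$ rigid in $(\mathrm{Im}\,\mathcal V)[D^{-1}]$. By rigidity, the functor from this category to $\Rep GL_d$ is then full on tensor products of $V$ and $V^*$. This gives $\cT_d\to\cA$.
\end{proof}

\subsection{Higher Verlinde categories}

Let $T_i$ and $L(i)$ be the indecomposable tilting and the simple $SL_2$-module of highest weight $i$, and put $St_j=T_{p^j-1}$. Let $I_s\subset\Tilt SL_2$ be the tensor ideal generated by $St_s$. It consists of the morphisms that factor through sums of $T_i$ with $i\ge p^s-1$. We use the following results.

\begin{enumerate}
\item[(V1)] $\Ver_{p^s}$ is a finite symmetric tensor category, compatible with extension of scalars. It contains $\Tilt SL_2/I_s$ as a full subcategory which includes the projectives, and $\Ver_{p^s}\subset\Ver_{p^{s+1}}$ \cite{BEO}.
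\item[(V2)] Its Grothendieck ring is a quotient of the character ring of $SL_2$, in which $[St_{s-1}]$ is not a zero divisor. For $a<p^s$, the class $[L(a)]$ is zero or the class of a simple object, and this object lies in $\Ver_{p^c}$ if $p^{s-c}$ divides $a$. Frobenius--Perron dimensions lie in $\mathbb Z[2\cos(\pi/p^s)]$ \cite[\S4]{BEO}.
\item[(V3)] An object whose composition factors lie in $\Ver_{p^c}$ lies in $\Ver_{p^{c+1}}$. This follows by counting simple objects in the list of tensor subcategories \cite[Corollary~4.61]{BEO}.
\item[(V4)] A finitely generated commutative ind-algebra in $\Ver_{p^s}$ has a nilpotent ideal whose quotient is an ordinary commutative algebra. This is maximal nilpotence, \cite[Theorem~A]{CFNO}, in the form of \cite[Theorem~7.2.2]{CEO2}.
\item[(V5)] A unital algebra in a finite tensor category is semisimple if and only if it has no non-zero nilpotent ideal, if and only if its category of modules is an exact module category \cite[Theorem~7.1]{CSZ}.
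\end{enumerate}
Adjoining a unit in (V5) shows that every algebra $X$ in $\Ver_{p^s}$ has a nilpotent ideal $J$ with $X/J$ semisimple.

\begin{lemma}\label{lem:ad}
There is a constant $C$, depending only on $p^s$, such that $\len Y\le\ad Y\le C\len Y$ and $\len Y\le\FPdim Y\le C\len Y$ for all $Y\in\Ver_{p^s}$.
\end{lemma}

\begin{proof}
The second pair of inequalities is clear. The operator $a_{\len Y}$ is non-zero on the sum of the composition factors of $Y$, hence on $Y$. Conversely, $Y$ is a quotient of $\len Y$ copies of a projective generator. That generator is the image of a tilting module $T$, so $\ad Y\le\dim T\cdot\len Y$.
\end{proof}

\section{From Steinberg splitting to algebras}\label{sec:St}

The aim of this section is Theorem~\ref{thm:null}, which realises a consistent system of identities and non-identities by an algebra in some $\Ver_{p^s}$. Lemma~\ref{lem:hull} reduces this to a question about morphisms in $D(GL_d)$, where $D(H):=D^b(\Rep H)$. We pass to a minimal subgroup on which no tensor product of these morphisms vanishes, and approximate it by finite subgroup schemes of $\Ga$. Steinberg splitting gives a functor to a Verlinde category for each of them. The iterated cohomology in the splitting formula keeps the levels bounded, so that we can pass to a limit.

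\subsection{Finite subgroups of the additive group}\label{sec:theta}

Regard $\Ga$, with coordinate $t$, as a root subgroup of $SL_2$. Then $St_j$ is the module of polynomials in $t$ of degree less than $p^j$. Let $\cE\subset\Ga$ be a subgroup scheme of order $p^s>1$. The coalgebra $St_s$ maps isomorphically onto $\cO(\cE)$. So $St_s$ is free over $\cE$, and every $\cE$-module $M$ extends uniquely to a $\Ga$-module of degree less than $p^s$. Let $z_i$ be the coefficient of $t^{p^i}$ in the action. For $a=\sum_{i<s}a_ip^i$ with $0\le a_i<p$, put
\[
B_j(z|M)=\frac{\ker z\cap\im z^{j-1}}{\ker z\cap\im z^{j}},\qquad
H_M(a)=B_{a_0+1}\bigl(z_0\,\big|\cdots B_{a_{s-1}+1}(z_{s-1}|M)\cdots\bigr).
\]

\begin{theorem}[{\cite[Theorem~3.18 and Lemma~3.19]{CF2}}]\label{thm:CF}
We have
\[
St_{s-1}\otimes M\cong\bigoplus_{0\le a<p^s}(St_{s-1}\otimes L(a))^{\oplus\dim H_M(a)}.
\]
The right-hand side is the restriction of a tilting module, by \cite[Lemma~3.3]{BEO}.
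\end{theorem}

We identify an object with its identity morphism, and a class in $H^n(H,\kk)$ with a morphism $\unit\to\unit[n]$ in $D(H)$.

\begin{proposition}\label{prop:theta}
There is a linear symmetric monoidal functor $\Theta\colon D(\cE)\to\Ver_{p^s}$ such that:
\begin{enumerate}
\item $[\Theta M]=\sum_a\dim H_M(a)\,[L(a)]$ for every module $M$. In particular, $\len\Theta M\le\dim M$.
\item If $\Theta(g)=0$ and $x$ is a cohomology class of positive degree, then $(g\otimes St_{s-1})^{\otimes p^s}\otimes x^n=0$ for large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write a tilting module as $T=T'\oplus T''$, where $T''$ collects the summands $T_i$ with $i\ge p^s-1$. Then $T''$ is projective over $\cE$. The module $T'$ has degree less than $p^s-1$. So it has the same invariants under $\cE$ and $\Ga$, and it contains no copy of $St_s$. Hence $T^{\Ga}$ surjects onto the space of stable $\cE$-morphisms $\unit\to T$, with kernel $(T'')^{\Ga}$. Grade the invariants by the absolute value of their weight.

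Apply this to tensor products of two tilting modules. We find that the category $\mathcal D$ of tilting modules and stable $\cE$-morphisms is a graded monoidal category. It is concentrated in degrees $0,\dots,p^s-2$, and its degree zero part is $\Tilt SL_2/I_s$. Projection to degree zero defines $\Theta$ on $\mathcal D$.

Let $Q=St_{s-1}^{\otimes2}$, with evaluation $\epsilon\colon Q\to\unit$. We have $\Theta(\epsilon)\ne0$, and $M\otimes Q\in\mathcal D$ for all $M$ by Theorem~\ref{thm:CF}. Define $\Theta(M)$ as the cokernel of
\[
\Theta\bigl(\id_M\otimes(\epsilon\otimes\id-\id\otimes\epsilon)\bigr)\colon\Theta(M\otimes Q\otimes Q)\to\Theta(M\otimes Q).
\]
This extends $\Theta$ to a symmetric monoidal functor on the stable category, by \cite[Lemma~5.4.6]{CF1}. The stable category is the quotient of $D(\cE)$ by the perfect complexes, so we obtain $\Theta$ on $D(\cE)$.

Part (1) follows from Theorem~\ref{thm:CF} by cancelling $[St_{s-1}]$. In (2), $g\otimes St_{s-1}$ is a morphism of $\mathcal D$ with no component in degree zero. Its $p^s$-th tensor power is therefore stably zero, so it factors through a perfect complex. A high power of $x$ annihilates that complex.
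\end{proof}

\subsection{Persistent sets of morphisms}

For a set $\cF$ of morphisms, let $\langle\cF\rangle$ be the set of finite tensor products of its members, repetitions allowed. We call $\cF$ \emph{persistent} if $\langle\cF\rangle$ contains no zero morphism. In that case a morphism $g$ is \emph{null} if $\cF\cup\{g\}$ is not persistent. A non-null morphism may be adjoined to $\cF$, and null morphisms then stay null.

Let $H$ be an affine group scheme of finite type and let $\cF$ be persistent in $D(H)$. We need three standard observations.

\begin{enumerate}
\item[(P1)] An object $Z$ is null if and only if $f\otimes Z=0$ for some $f\in\langle\cF\rangle$, since $Z$ is a summand of $Z\otimes Z^*\otimes Z$. Null objects form a thick tensor ideal: if $f,f'$ annihilate the outer terms of a triangle, then $f\otimes f'$ annihilates the middle one.
\item[(P2)] The null classes of even degree are the homogeneous elements of an ideal.
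\item[(P3)] If $f\otimes\cone(\zeta)=0$ for a class $\zeta$, then $f$ is divisible by $\zeta$. So $\zeta$ and $\cone(\zeta)$ are not both null.
\end{enumerate}

Put $W=\Hom(H,\Ga)=H^1(H,\kk)$. For $\psi\in W$, let $\psi^{[i]}\in W$ be the $p^i$-th power of the function $\psi$, and let $J(\psi)=\psi^*St_1$. The Bockstein $\beta\colon W\to H^2(H,\kk)$ is additive and satisfies $\beta(c\psi)=c^p\beta\psi$. Up to a non-zero scalar, $\beta\psi$ is represented by the sequence
\[
0\to\unit\to J(\psi)\xrightarrow{d/dt}J(\psi)\to\unit\to0.
\]
Hence $\cone(\beta\psi)$ is null if $J(\psi)$ is. Finally, let $\cO_e\subset\cO(\Ga^m)$ be the module of polynomials of total degree at most $e$, and let $\iota_e\colon\unit\to\cO_e$ be the inclusion.

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item $\beta\psi\otimes J(\psi)=0$.
\item Let $\chi=(\chi_1,\dots,\chi_m)\colon H\to\Ga^m$ be a homomorphism and let $e<p^j$. If $\beta(\chi_a^{[i]})$ is null for all $a$ and all $i<j$, then $f\otimes\chi^*\iota_e\neq0$ for all $f\in\langle\cF\rangle$.
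\end{enumerate}
\end{lemma}

\begin{proof}
Grade $\cO(\Ga^m)$ by total degree and let $Z=St_j^{\boxtimes m}$. Over the $j$-th Frobenius kernel, $Z$ is free of rank one. So $H^n(\Ga^m,Z)$ is the cohomology of the quotient group, which lies in degrees at least $np^j$ by the normalised cobar complex. Consequently, if $N$ is a graded module in degrees at least $-r$, then
\begin{equation}\label{eq:degrees}
H^n(\Ga^m,Z\otimes N)\text{ lies in degrees at least }np^j-r .
\end{equation}

For (1), take $m=j=1$. The class $\beta(t)\otimes Z\in H^2(\Ga,Z\otimes Z^*)$ has degree $p$, while \eqref{eq:degrees} gives the lower bound $p+1$.

For (2), let $\epsilon\colon(\cO_e/\unit)[-1]\to\unit$ be the fibre of $\iota_e$. The class $\epsilon^{\otimes n}\otimes Z$ has degree zero, while \eqref{eq:degrees} gives the lower bound $np^j-ne-mp^j$. So it vanishes for large $n$. If $f\otimes\chi^*\iota_e=0$, then $f$ factors through $\chi^*\epsilon\otimes\id$, and so $f^{\otimes n}\otimes\chi^*Z=0$. But $\chi^*Z$ is the tensor product of the $J(\chi_a^{[i]})$ with $i<j$. By (P3), these can be adjoined to $\cF$ one at a time, which is a contradiction.
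\end{proof}

\begin{lemma}\label{lem:form}
Let $\cF$ be countable and persistent, and suppose that some $\zeta=\beta\psi_0$ is not null. Then $\cF$ can be enlarged to a countable persistent set containing $\zeta$ for which there is a linear form $\lambda$ on $W$ with $\lambda(\psi_0)=1$, such that $\beta\psi-\lambda(\psi)^p\zeta$ is null for all $\psi\in W$.
\end{lemma}

\begin{proof}
Adjoin $\zeta$. Given $\psi$, we claim that $J(\psi-c\psi_0)$ is non-null for some $c\in\kk$. Adjoining it makes $\beta\psi-c^p\zeta$ null, by Lemma~\ref{lem:weights}(1). Repeating this along a countable basis of $W$ then proves the lemma.

Suppose that the claim fails. By (P3), each $\beta\psi-c^p\zeta$ divides a member of $\langle\cF\rangle$. As $\kk$ is uncountable, a single $f\in\langle\cF\rangle$ can be written as $(\beta\psi-c^p\zeta)g_c$ for uncountably many $c$. Morphism spaces in $D(H)$ have countable dimension, so the $g_c$ are linearly dependent. Clearing denominators, $f$ is annihilated by a non-zero homogeneous polynomial in $\beta\psi$ and $\zeta$. Each linear factor of this polynomial divides a member of $\langle\cF\rangle$. Hence $0\in\langle\cF\rangle$, a contradiction.
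\end{proof}

If every $\beta\psi$ is null, we put $\lambda=0$. In both cases, define linear forms $\lambda_i(\psi)=\lambda(\psi^{[i]})^{1/p^i}$ for $i\ge0$.

Recall from \cite[IV, \S3.6]{DG} that $H\mapsto W$ is an anti-equivalence between the group schemes which embed in some $\Ga^m$ and the finitely generated modules over the twisted polynomial ring in $\psi\mapsto\psi^{[1]}$. Each such group is a product of copies of $\Ga$, its Frobenius kernels and $\mathbb Z/p$. In particular, its second cohomology is spanned by Bocksteins and products of classes of degree one \cite[I.4]{Ja}.

\begin{proposition}\label{prop:minimal}
Let $H\ne1$ be unipotent. Suppose that the countable set $\cF$ is persistent on $H$, but on no proper closed subgroup. Enlarge $\cF$ and choose $\lambda$ as above. Then $\bigcap_i\ker\lambda_i=0$, and $H$ embeds in some $\Ga^m$.
\end{proposition}

\begin{proof}
Suppose that $\psi\ne0$ is killed by all $\lambda_i$. Some $f\in\langle\cF\rangle$ vanishes on $\ker\psi$. By adjunction, its tensor product with $\unit\to\cO(H/\ker\psi)$ is zero. The module $\cO(H/\ker\psi)$ embeds in $\psi^*\cO(\Ga)$ compatibly with $1$, and cohomology commutes with filtered colimits. So $f\otimes\psi^*\iota_e=0$ for large $e$. This contradicts Lemma~\ref{lem:weights}(2), and proves the first assertion. As $W\neq0$, it follows that $\lambda\ne0$.

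Let $N$ be the intersection of the kernels of all $\psi\in W$. Then $H/N$ embeds in some $\Ga^m$ and $H^1(H/N,\kk)=W$. Suppose that $N\ne1$. Then $H^1(N,\kk)^H\ne0$ by unipotence, so the five-term sequence gives a non-zero class in $H^2(H/N,\kk)$ which inflates to zero. Thus we have a relation
\[
u:=\sum_{a<b}c_{ab}\psi_a\psi_b+\beta\psi'=0\quad\text{in }H^2(H,\kk),
\]
with linearly independent $\psi_a$ and $(c,\psi')\ne0$. Extend $c$ to an alternating matrix.

The cohomology of $H$ carries natural semilinear Steenrod operations satisfying the Cartan formula \cite{May,SFB}. For odd $p$, their only non-zero values on $\psi$ and $\beta\psi$ are
\[
\mathrm P^0\psi=\psi^{[1]},\quad\beta\mathrm P^0\psi=\beta\psi,\quad\mathrm P^0\beta\psi=\beta(\psi^{[1]}),\quad\mathrm P^1\beta\psi=(\beta\psi)^p.
\]
For $p=2$, we have $\mathrm{Sq}^0\psi=\psi^{[1]}$ and $\mathrm{Sq}^1\psi=\psi^2=\beta\psi$.

Let $i\ge1$. For odd $p$, apply $\beta\mathrm P^0,\mathrm P^1,\mathrm P^p,\dots,\mathrm P^{p^{i-2}},\beta\mathrm P^{p^{i-1}}$ to $u$, in this order. For $p=2$, apply $\mathrm{Sq}^1,\mathrm{Sq}^2,\dots,\mathrm{Sq}^{2^{i-1}}$ and square the result. In both cases we get
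\[
\sum_{a,b}c_{ab}^{p^{i+1}}(\beta\psi_a)^{p^i}\beta(\psi_b^{[i]})=0.
\]
Reduce modulo null classes. Since no power of $\zeta$ is null, this gives $\sum c_{ab}\lambda_0(\psi_a)\lambda_i(\psi_b)=0$. Starting instead from $(\mathrm P^0)^nu$, or $(\mathrm{Sq}^0)^nu$, gives $\sum c_{ab}\lambda_n(\psi_a)\lambda_{n+i}(\psi_b)=0$.

By the first assertion, the $\lambda_n$ span the dual of the space spanned by the $\psi_a$. As $c$ is alternating, we conclude that $c=0$. Then $\beta(\psi'^{[n]})=0$ for all $n$, so $\psi'=0$ by the first assertion again. This contradiction shows that $N=1$.
\end{proof}

\subsection{Approximation by finite subgroups}

\begin{proposition}\label{prop:approx}
In the situation of Proposition~\ref{prop:minimal}, let $M$ be an $H$-module. There are an integer $c$ and finite subgroup schemes $\cE_j\subset H$, for $j\gg0$, each with an embedding in $\Ga$, whose functors $\Theta_j$ have the following properties.
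\begin{enumerate}
\item $\Theta_j(M)\in\Ver_{p^{c+1}}$ for all large $j$.
\item For each $f\in\cF$, we have $\Theta_j(f)\neq0$ for all large $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $H=\prod_{a=1}^mH_a$ with $H_a\subset\Ga$, and let $t_a$ be the coordinates. Let $W_j\subset W$ be spanned by the $t_a^{[i]}$ with $i<j$. Take $j$ so large that $\lambda|_{W_j}\ne0$ and $W_j$ contains $\Hom(H_a,\Ga)$ for every finite factor $H_a$.

\emph{Step 1: the subgroup.} This is a Pad\'e approximation. Let $s\ge1$ be minimal such that a relation $\lambda_s=\sum_{i<s}c_i\lambda_i$ holds on $W_j$. Define a linear form $\lambda'$ as follows. It agrees with $\lambda$ on $W_{s+j}$. On the remaining basis vectors $t_a^{[i]}$, where $H_a=\Ga$ and $i\ge s+j$, it is defined recursively so that $\lambda'_s=\sum_{i<s}c_i\lambda'_i$ holds on all of $W$. Note that $\lambda'_i=\lambda_i$ on $W_j$ for $i\le s$.

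The subspace $W'=\bigcap_{i<s}\ker\lambda_i'$ is stable under $\psi\mapsto\psi^{[1]}$, and it has codimension $s$ by minimality. Let $\cE=\cE_j\subset H$ be the subgroup scheme of order $p^s$ with $\Hom(\cE,\Ga)=W/W'$. Choose $t\in W$ with $\lambda'_i(t)=\delta_{i,s-1}$ for $i<s$. By triangularity, $t,\dots,t^{[s-1]}$ is a basis of $W/W'$. So $t$ embeds $\cE$ in $\Ga$, and
\begin{equation}\label{eq:coeff}
\lambda'(\psi)\text{ is the coefficient of }t^{[s-1]}\text{ in }\psi|_{\cE}.
\end{equation}

\emph{Step 2: proof of (1).} Let $W_M$ be the intersection of $W$ with the span of the matrix coefficients of $M$. It is finite-dimensional, so we can fix $c\geq1$ with $W_M\cap\bigcap_{i<c}\ker\lambda_i=0$. Take $j$ with $W_M\subset W_j$. If $s\le c$, there is nothing to prove.

Otherwise, let $M'$ result from the first $c$ steps in the formation of some $H_M(a)$. As $H$ is commutative, $M'$ is an $H$-subquotient of $M$, and $z_{s-1},\dots,z_{s-c}$ act on it as zero. If $H$ acted non-trivially, $M'$ would have a two-dimensional subquotient with extension class $0\ne\psi\in W_M$. Then $\psi|_\cE$ would be a combination of the $t^{[i]}$ with $i<s-c$. By \eqref{eq:coeff}, we would get $\lambda_i(\psi)=\lambda_i'(\psi)=0$ for $i<c$, contrary to the choice of $c$.

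So $H$ acts trivially on $M'$, and $H_M(a)=0$ unless $p^{s-c}$ divides $a$. Now (1) follows from Proposition~\ref{prop:theta}(1), (V2) and (V3).

\emph{Step 3: a persistent set on $\cE\times H$.} Let $q$ and $\rho$ be the projections to $\cE$ and $H$, and let $\pi=q+\rho\colon\cE\times H\to H$. Put $St=St_{s-1}$ and $x=\beta(t^{[s-1]})\in H^2(\cE,\kk)$.

The class $x\otimes St$ is represented by a sequence $0\to St\to St_s\to St_s\to St\to0$, so it is stably invertible. Moreover, $St^{\otimes 2}$ has no summand $T_i$ with $i\ge p^s-1$, so no non-zero endomorphism of $St$ is stably zero. Hence $x$ acts injectively on $\Ext_\cE^*(St,St)$. We claim that
\[
\mathcal G=\pi^*\cF\cup\{q^*St,\ \cone(\pi^*\zeta-q^*x)\}
\]
is persistent. If not, use the automorphism $(q,\pi)$ of $\cE\times H$, together with (P1) and (P3). For some $f\colon X\to Y$ in $\langle\cF\rangle$, we obtain an equation
\[
f\otimes\id_{St}=(\zeta-x)g\quad\text{in }\Hom^*_{D(H)}(X,Y)\otimes\Ext^*_\cE(St,St).
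\]
The component of $g$ of highest degree in the second factor must be killed by $x$. So $g=0$ and $f=0$, which proves the claim.

We have $\pi^*\zeta-q^*x=\beta\psi'$ for $\psi'=\psi_0\pi-t^{[s-1]}q$. The object $J(\psi')$ is not null, since $\cone(\beta\psi')$ is not. Adjoining it to $\mathcal G$ makes $\pi^*\zeta-q^*x$ null. Then $q^*x$ is not null, and we adjoin it too.

The classes $q^*\beta(t^{[i]})$ with $i<s-1$ are null by Lemma~\ref{lem:weights}(1), since $St=\bigotimes_{i<s-1}J(t^{[i]})$. So by \eqref{eq:coeff}, modulo null classes,
\[
\beta(\psi\rho)=\beta(\psi\pi)-\beta(\psi q)\equiv(\lambda(\psi)-\lambda'(\psi))^p\,\pi^*\zeta\qquad(\psi\in W).
\]
This vanishes for $\psi\in W_{s+j}$. Lemma~\ref{lem:weights}(2) now gives
\begin{equation}\label{eq:nonzero}
g\otimes\rho^*\iota_e\ne0\quad\text{for all }g\in\langle\mathcal G\rangle\text{ and }e<p^{s+j}.
\end{equation}

\emph{Step 4: proof of (2).} Let $\cO(H)_e$ be spanned by the monomials in the $t_a$ of total degree at most $e$ in which the exponent of $t_a$ is less than the order of $H_a$. It is a subcoalgebra of $\cO(H)$ and an $H$-submodule of $\cO_e$. These spaces form an algebra filtration stable under the antipode. Choose $b$, independently of $j$, such that $f$ comes from the derived category of the modules with coefficients in $\cO(H)_b$.

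Suppose that $\Theta_j(f)=0$. By Proposition~\ref{prop:theta}(2), for large $n$ the morphism
\[
g=(\pi^*f\otimes q^*St)^{\otimes p^s}\otimes q^*x^n\colon X\to Y
\]
of $\langle\mathcal G\rangle$ vanishes on $\cE\times1$. It comes from the derived category of the $\cE\times H$-modules whose $H$-coefficients lie in $\cO(H)_e$, where $e=p^sb$. On that abelian category, restriction to $\cE$ has the exact right adjoint $-\boxtimes\cO(H)_e$. Hence the composite of $g$ with the coaction $Y\to Y|_\cE\boxtimes\cO(H)_e$ is zero.

The tensor identity $y\otimes\phi\mapsto\sum y_{(0)}\otimes S(y_{(1)})\phi$ maps $Y|_\cE\boxtimes\cO(H)_e$ to $Y\otimes\rho^*\cO(H)_{2e}$. It takes the coaction to $y\mapsto y\otimes1$. Thus $g\otimes\rho^*\iota_{2e}=0$, which contradicts \eqref{eq:nonzero} as soon as $p^j>2b$.
\end{proof}

\subsection{A Nullstellensatz}

\begin{theorem}\label{thm:null}
Let $\cJ$ be a tensor ideal of $\cB$ containing some $a_{d_0+1}$. Let $\cF$ be a countable set of morphisms of $\cB$ which is persistent in $\cB/\cJ$. Then there is an algebra $X$ in some $\Ver_{p^s}$, over an algebraically closed extension of $\kk$, such that $\phi(X)=0$ for all $\phi\in\cJ$ and $\theta(X)\ne0$ for all $\theta\in\cF$.
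\end{theorem}

\begin{proof}
\emph{Step 1: passage to $GL_d$.} Enlarge $\cJ$ to a tensor ideal which is maximal subject to being disjoint from $\langle\cF\rangle$. Then a tensor product of morphisms outside $\cJ$ lies outside $\cJ$. Let $d$ be maximal with $a_d\notin\cJ$. If $d=0$, take $X=0$. Otherwise, Lemma~\ref{lem:hull} gives a faithful functor $\cB/\cJ\to\cA$ and a functor $\cT_d\to\cA$.

Put $U=V\otimes V\otimes V^*$. For any symmetric monoidal functor $F$ on $\cT_d$, a multiplication on $F(V)$ is the same as a morphism $\mu\colon F(U)\to\unit$. Each $\phi\in\cB(n,r)$, bracketed from the left, defines a morphism
\[
\hat\phi\colon V^{\otimes n}\otimes V^{*\otimes r}\to U^{\otimes(n-r)}
\]
such that $\mu^{\otimes(n-r)}\circ F(\hat\phi)$ is adjoint to the evaluation of $\phi$. The associator is encoded in the same way.

List the following countably many morphisms as $r_1,r_2,\dots$: the identity minus the symmetry of $U^{\otimes2}$, the associator, and $\hat\phi$ for $\phi$ in a basis of $\cJ$. Let $h_{N,k}$ be the sum of all morphisms $\id\otimes r_i\otimes\id$ with $i\le k$ and target $U^{\otimes N}$. For $f\in\langle\cF\rangle$, let $\hat f\colon E_f\to U^{\otimes N}$ be the tensor product of the corresponding $\hat\theta$. Consider the morphisms
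\[
f_k\colon E_f\xrightarrow{\hat f}U^{\otimes N}\to\cone(h_{N,k})\quad\text{in }D(GL_d).
\]
They form a countable persistent set. Indeed, tilting modules have no higher extensions. So if a tensor product of the $f_k$ vanished, the corresponding product of the $\hat f$ would factor through the last differential of the tensor product of the cones. In $\cA$, that differential is killed by a tensor power of $\mu$. A member of $\langle\cF\rangle$ would then vanish in $\cA$, which is impossible.

\emph{Step 2: a functor to $\Ver_{p^s}$.} We construct an algebraically closed field $K\supset\kk$ and a linear symmetric monoidal functor $F$ from $\cT_d$ to some $\Ver_{p^s}$ over $K$ such that
\begin{equation}\label{eq:notin}
\im F(\hat f)\not\subset\im F(h_{N,k})\quad\text{for all }f\text{ and }k.
\end{equation}
Restriction from $D(GL_d)$ to the unitriangular subgroup is faithful, by Kempf's theorem \cite[II.4.7]{Ja} and the linear reductivity of the torus. So there is a minimal unipotent subgroup scheme $H$ on which the $f_k$ are persistent. If $H=1$, let $F$ be the forgetful functor.

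Otherwise, apply Proposition~\ref{prop:approx} with $M=V$. For large $j$, the functor $\Theta_j$ sends $\cT_d$ to $\Ver_{p^{c+1}}$, and $\len\Theta_j(T)\le\dim T$. Each instance of \eqref{eq:notin} holds for $\Theta_j$ once $j$ is large, because $\Theta_j(f_k)\ne0$.

Now $\Ver_{p^{c+1}}$ is the module category of a finite-dimensional algebra, and its tensor product is given by a finite-dimensional bimodule. Let $K$ be an ultrapower of $\kk$ along a non-principal ultrafilter on the indices $j$. The ultraproduct of a sequence of objects of bounded length is then an object of $\Ver_{p^{c+1}}$ over $K$. This construction is exact and monoidal. So the ultraproduct $F$ of the $\Theta_j$ satisfies \eqref{eq:notin}.

\emph{Step 3: the multiplication.} Consider the finitely generated commutative ind-algebra
\[
R=\bigoplus_{N\ge0}F(U)^{\otimes N}\Big/\sum_k\im F(h_{N,k}).
\]
Let $\mathfrak a_\theta\subset R$ be the ideal generated by the image of $F(\hat\theta)$, for $\theta\in\cF$. By \eqref{eq:notin}, no finite product of these ideals is zero, so no such product is nilpotent. By (V4), their images in an ordinary finitely generated $K$-algebra $\bar R$ have the same property. Since $\bar R$ has finitely many minimal primes, one of them, $\mathfrak q$, contains the image of no $\mathfrak a_\theta$.

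Let $L$ be the algebraic closure of the fraction field of $\bar R/\mathfrak q$. The homomorphism $R\to L$ defines a multiplication on $X=F(V)\otimes_KL$. It is associative, annihilates $\cJ$, and annihilates no $\theta\in\cF$.
\end{proof}

\section{The exponent}

\subsection{Upper bounds from alternation}\label{sec:upper}

We consider sequences $M=(M_n)_{n\ge0}$, where $M_n$ is a finite-dimensional $S_n$-module. Their product is
\[
(M\cdot M')_n=\bigoplus_i\mathrm{Ind}_{S_i\times S_{n-i}}^{S_n}(M_i\otimes M'_{n-i}).
\]

\begin{definition}
A sequence is \emph{basic} if it has the form $E_n=(T\otimes Y^{\otimes n})^\Gamma$, where $\Gamma$ is a product of general linear groups and $T,Y$ are tilting $\Gamma$-modules. A sequence $M$ is \emph{covered} if there are finitely many basic sequences with the following property. Each $M_n$ has a filtration, of length bounded by a polynomial in $n$, whose layers are quotients of their $n$-th terms.
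\end{definition}

A product of basic sequences is basic: use $\Gamma\times\Gamma'$, $T\otimes T'$ and $Y\oplus Y'$. The one-dimensional sequences concentrated in degree $0$ or $1$ are basic, with $\Gamma=GL_1$. Covered sequences are closed under quotients, extensions, products and the shifts $n\mapsto M_{n+b}|_{S_n}$.

\begin{lemma}\label{lem:coinv}
Fix a product $\Gamma$ of general linear groups and a tilting module $Y$. Let $T^{(n)}$ be tilting modules whose weights have size $O(n)$. Then
\[
\dim\bigl((T^{(n)}\otimes Y^{\otimes n})^\Gamma\bigr)_{S_n}\le\dim T^{(n)}\cdot e^{o(n)},
\]
where $S_n$ permutes the factors $Y$.
\end{lemma}

\begin{proof}
Let $N$ be a $\Gamma$-module whose weights have height at most $h$ in absolute value. Its cohomology is the weight zero part of its cohomology over a maximal unipotent subgroup. Filter that subgroup by root subgroups and $N$ by weight spaces. The algebra $H^*(\Ga,\kk)$ is generated by classes of degree $1$ and weight $p^i$, and classes of degree $2$ and weight $p^{i+1}$, for $i\ge0$ \cite[I.4]{Ja}. Only $O(\log h)$ generators have weight at most $h$. Hence
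\begin{equation}\label{eq:Gcoh}
H^i(\Gamma,N)=0\ \text{ for }i>h,\qquad\dim H^i(\Gamma,N)\le\dim N\cdot e^{O(\log^2h)}.
\end{equation}

Next, by Nakaoka \cite{Na1,Na2}, $H_*(S_n,\kk)$ embeds in $H_*(S_\infty,\kk)$. The latter is a free graded-commutative algebra. Its generators of degree $i$ are indexed by sequences of $O(\log i)$ integers of size $O(i)$, so there are $e^{O(\log^2i)}$ of them. Its Poincar\'e series therefore converges on the open unit disc. The module $Y^{\otimes n}$ is a sum of polynomially many permutation modules on Young subgroups with $\dim Y$ factors. It follows that
\begin{equation}\label{eq:Scoh}
\dim H_i(S_n,Y^{\otimes n})\le e^{o(n)}\quad\text{uniformly for }i=O(n).
\end{equation}

Choose $h=O(n)$ bounding the heights of the weights of $T^{(n)}\otimes Y^{\otimes n}$. Tensor this module over $S_n$ with a free resolution of $\kk$, truncated after degree $h+2$. We get a bounded complex $C$ of tilting modules. The space in question is $H_0(C^\Gamma)$, which is the degree zero hypercohomology of $C$. By the hypercohomology spectral sequence and \eqref{eq:Gcoh}, its dimension is at most
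\[
\sum_{i\le h}\dim H^i\bigl(\Gamma,T^{(n)}\otimes H_i(S_n,Y^{\otimes n})\bigr).
\]
Now apply \eqref{eq:Gcoh} and \eqref{eq:Scoh}.
\end{proof}

Let $\alpha_{m,\ell}\in\kk S_{m\ell}$ be the antisymmetriser of $\ell$ blocks of $m$ letters. On $X^{\otimes m\ell}$, it acts as $a_\ell$ acts on $(X^{\otimes m})^{\otimes\ell}$.

\begin{proposition}\label{prop:upper}
Let $M$ be covered. If $\alpha_{m_1,\ell_1+1}\otimes\dots\otimes\alpha_{m_k,\ell_k+1}$ annihilates $M_n$ for all large $n$, then
\[
\limsup_{n\to\infty}(\dim M_n)^{1/n}\le\max_i\ell_i^{1/m_i}.
\]
\end{proposition}

\begin{proof}
Let $k=1$ and drop the indices. The case $\ell=0$ is trivial. It suffices to bound a quotient $Q$ of a basic module $(T\otimes Y^{\otimes n})^\Gamma$ that is annihilated by $\alpha_{m,\ell+1}$.

Write $n=mu+r$ with $r<m$, and restrict to the group $S_u$ permuting $u$ blocks. It acts on $Q$ through $\kk S_u/(a_{\ell+1})=\End_{GL_\ell}(V^{\otimes u})$, where now $\dim V=\ell$. So $Q$ is a quotient of
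\[
\End_{GL_\ell}(V^{\otimes u})\otimes_{\kk S_u}(T\otimes Y^{\otimes n})^\Gamma
=\Bigl(\bigl(V^{*\otimes u}\otimes T\otimes Y^{\otimes r}\otimes(V\otimes Y^{\otimes m})^{\otimes u}\bigr)^{GL_\ell\times\Gamma}\Bigr)_{S_u}.
\]
By Lemma~\ref{lem:coinv}, this has dimension at most $\ell^ue^{o(u)}$, as required.

For $k>1$, let $\alpha\in\kk S_b$ be the first factor. The quotient of $M$ by the submodules generated by $\alpha M$ is bounded by the case $k=1$. The submodule of $M_{n+b}$ generated by $\alpha M_{n+b}$ has dimension at most $(n+b)^b\dim\alpha M_{n+b}$. The $S_n$-modules $\alpha M_{n+b}$ form a quotient of a shift of $M$, and the product of the remaining factors annihilates them. We conclude by induction.
\end{proof}

Let $P=(P_n)_{n\ge1}$. Let $C_d\subset P$ be the multilinear part of the T-ideal generated by all polynomials $\psi\circ(a_d\otimes\id)$. It is generated by finitely many multilinear polynomials, namely the Capelli polynomials with some separating variables omitted.

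\begin{proposition}\label{prop:covered}
The sequence $P/C_{d+1}$ is covered for every $d\ge0$.
\end{proposition}

\begin{proof}
We use induction, starting from $P/C_1=0$. Let $d\ge1$ and put $C=C_d$. We show that $P/C^e$ is covered for all $e$, and that the image of $C^e$ in $P/C_{d+1}$ is covered for some $e$.

\emph{Step 1: $P/C^e$.} If $d=1$, this is a finite sum of powers of the sequence concentrated in degree one. Let $d\ge2$. The layer $C^i/C^{i+1}$ is spanned by products
\[
v_0\,f_1(\mathbf u_1)\,v_1\cdots f_i(\mathbf u_i)\,v_i .
\]
Here the $f_j$ are among the finitely many generators, the $\mathbf u_j$ are tuples of words, and the $v_j$ are possibly empty words. Filter the layer by the total length of the $\mathbf u_j$. In degree $n$, this filtration has at most $n$ steps.

In the associated graded, the product depends on each word only modulo $C$. For the $v_j$ this is clear. Suppose that an entry of $\mathbf u_j$ is replaced by $vf(\mathbf u')v'$. Then $f_j(\mathbf u_j)$ expands into terms $wf(\mathbf u')w'$. The tuple $\mathbf u'$ is shorter than $\mathbf u_j$, since $f_j$ has at least two variables, so these terms lie in a lower step.

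Hence each step is a quotient of a finite sum of products of copies of $P/C$ and $\kk\oplus P/C$. These are covered by the induction hypothesis.

\emph{Step 2: trace operators.} Multilinear trace polynomials in $n$ variables have the basis $\tr(w_1)\cdots\tr(w_k)\,w_0$, indexed by $S_{n+1}$, where $w_0$ may be empty. By \eqref{eq:SW}, evaluation on $d\times d$ matrices maps them onto the basic module
\[
E_n=(\End(V)\otimes\End(V)^{*\otimes n})^{GL_d},
\]
and the kernel is the ideal $(a_{d+1})$. Let $\mathrm{CH}$ be the multilinear Cayley--Hamilton polynomial. The combinatorial argument of Razmyslov and Procesi \cite{Ra,Pr} shows that this ideal is spanned by the expressions
\begin{equation}\label{eq:CH}
\tau\,v\,\mathrm{CH}(w_1,\dots,w_d)\,v'\qquad\text{and}\qquad\tau\,v\,\tr\bigl(\mathrm{CH}(w_1,\dots,w_d)w_{d+1}\bigr).
\end{equation}
Here $\tau$ is a product of traces, the $w_i$ are words, and $v,v'$ are possibly empty words.

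For a group $x_1,\dots,x_d$ of antisymmetrised variables and a word $w$, let $\delta(w)$ be the sum of the $d$ substitutions $x_i\mapsto wx_i$. It commutes with $a_d$. Apply Lemma~\ref{lem:hull} to $\cB/(a_{d+1})$. In $\cA$, formula \eqref{eq:trace} identifies $\delta(w)$ with the trace of left multiplication by $w$. So the following statements hold in $\cA$.
\begin{enumerate}
\item[(i)] $\delta(w)$ does not depend on the antisymmetrised group to which it is applied. These operators commute, and $\delta(ww')=\delta(w'w)$.
\item[(ii)] $\mathrm{CH}(w_1,\dots,w_d)$ and $\tr(\mathrm{CH}(w_1,\dots,w_d)w_{d+1})$ vanish, when traces are read as $\delta$ and words act by left multiplication on one further variable.
\end{enumerate}
These are substitution instances of finitely many identities, namely those in which the words are letters. By Lemma~\ref{lem:hull}, there is therefore an $e_0$ such that (i) and (ii) hold in $\cB/(a_{d+1})$ whenever $e_0$ antisymmetrised groups are available.

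\emph{Step 3: the image of $C^e$, for $e=e_0+1$.} It is spanned by the elements $\omega(w_1x_1,\dots,w_rx_r)$. Here $\omega$ runs through finitely many multilinear polynomials, each with $e$ disjoint antisymmetrised groups. The $w_i$ are possibly empty words and the $x_i$ are letters.

For trace monomials $\tau_iw_i$, define
\[
\Psi(\tau_1w_1,\dots,\tau_rw_r)=\bigl(\delta(\tau_1\cdots\tau_r)\,\omega\bigr)(w_1x_1,\dots,w_rx_r)\in P/C_{d+1}.
\]
This is well defined by (i). We claim that it vanishes if the $i$-th argument is one of the expressions \eqref{eq:CH}. By (i), we may first apply the traces from the other arguments. We may then apply those from the $i$-th argument to $e_0$ groups that do not contain the $i$-th variable. The result is zero by (ii), before any substitution is made in the other variables.

So $\Psi$ factors through $E$ in each argument. The image of $C^e$ is therefore a quotient of a finite sum of products of $E$ and the sequence concentrated in degree one.
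\end{proof}

\subsection{Lower bounds from semisimple algebras}\label{sec:lower}

We work in $\Ver_{p^s}$ over an algebraically closed field $L\supset\kk$. For an algebra $B$ in it, let $c_n(B)$ be the dimension of the $L$-span of the image of $P_n$ in $\Hom(B^{\otimes n},B)$.

\begin{lemma}\label{lem:Azumaya}
If $B$ is simple, then $B\otimes B^{\mathrm{op}}\to\underline{\End}(B)=B\otimes B^*$ is an isomorphism.
\end{lemma}

\begin{proof}
A nilpotent ideal of the centre $Z$ of $B$ generates a nilpotent ideal of $B$, so it is zero. By (V4), $Z$ is an ordinary reduced algebra. It has no non-trivial idempotents, so $Z=\unit$.

Let $R$ be the image of $B\otimes B^{\mathrm{op}}$. It has the faithful simple module $B$, hence no non-zero nilpotent ideal. By (V5), the $R$-modules form an exact module category. The internal endomorphism algebra of $B$ in this category is $Z=\unit$. By \cite[Theorem~7.10.1]{EGNO}, the functor $Y\mapsto B\otimes Y$ is an equivalence onto a direct summand of it.

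So the submodule $R\subset B\otimes B^*$ equals $B\otimes Y$ for some $Y\subset B^*$. It contains the coevaluation, which forces $Y=B^*$. Our map is thus an epimorphism between objects of equal Frobenius--Perron dimension.
\end{proof}

\begin{lemma}\label{lem:simple}
If $B$ is simple, then $\liminf c_n(B)^{1/n}\ge\FPdim B$.
\end{lemma}

\begin{proof}
Let $d=\ad B$. Iterating Lemma~\ref{lem:Azumaya}, the word $z_0x_1z_1\cdots x_dz_d$ induces an isomorphism $B^{\otimes(d+1)}\to\underline{\Hom}(B^{\otimes d},B)$. Hence its antisymmetrisation $\omega$ in the $x_i$ is non-zero on $B$.

By the same lemma, $Y=B\otimes B$ carries the non-degenerate pairing
\[
\tau(y_1,y_2;y_3,y_4)=\Tr(x\mapsto y_1y_3\,x\,y_4y_2).
\]
For $\sigma\in S_u$, consider the morphism $\omega\otimes(\tau^{\otimes u}\circ(\sigma\otimes\id))$, where $\sigma$ permutes the first arguments of the $u$ pairings. By repeated use of \eqref{eq:trace}, it is the value on $B$ of a multilinear polynomial of degree $4u+2d+1$. So $c_{4u+2d+1}(B)$ is at least the dimension $b_u$ of the image of $LS_u$ in $\End(Y^{\otimes u})$.

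Fix $m$, and let $\ell=[Y^{\otimes2m}:\unit]$. As $Y$ is self-dual, $\ell$ is at least the sum of the squares of the composition multiplicities of $Y^{\otimes m}$. So $\ell\ge\kappa\FPdim(Y)^{2m}$, with $\kappa>0$ independent of $m$.

Let $S_v$ permute $v=\lfloor u/2m\rfloor$ blocks $Y^{\otimes2m}$, and pass to the associated graded of a composition series of $Y^{\otimes 2m}$. We see that $b_u$ is at least the dimension of the image of $LS_v$ in $\End((L^\ell)^{\otimes v})$. By \eqref{eq:SW}, this image is $\End_{GL_\ell}((L^\ell)^{\otimes v})$, whose dimension is the same as in characteristic zero. By Schur--Weyl duality and the Cauchy--Schwarz inequality, that dimension is at least $\ell^{2v}/\binom{v+\ell^2-1}{v}$. Thus
\[
\liminf_{u\to\infty}b_u^{1/u}\ge\kappa^{1/m}\FPdim(B)^4.
\]
Let $m\to\infty$. Since $B$ is unital, $c_n(B)$ is non-decreasing, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:lower}
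If $S$ is semisimple and subordinate to $A$, then $\liminf c_n(A)^{1/n}\ge\FPdim S$.
\end{proposition}

\begin{proof}
We may assume that $S=B_1\times\dots\times B_r$ with $r\ge1$ and all $B_i$ simple. Let $b_n$ be the dimension of the $L$-span of the image of $\cB(n,r)$ in $\Hom(S^{\otimes n},S^{\otimes r})$.

Distribute the $n$ variables into $r$ non-empty sets, and take a multilinear polynomial $f_i$ in the $i$-th set. Follow $f_1\otimes\dots\otimes f_r$ by the projection to $B_1\otimes\dots\otimes B_r$. The result vanishes on all summands of $S^{\otimes n}$ except the one in which the $i$-th set lies in $B_i$ for each $i$. Therefore
\[
b_n\ge\sum_{\substack{n_1+\dots+n_r=n\\ n_i\geq1}}\binom{n}{n_1,\dots,n_r}c_{n_1}(B_1)\cdots c_{n_r}(B_r).
\]
By Lemma~\ref{lem:simple}, $\liminf b_n^{1/n}\ge\sum_i\FPdim B_i=\FPdim S$.

Let $\phi\in\cB(n,r)$, and insert its outputs into the gaps of $z_0\_z_1\cdots\_z_r$ in each of the $r!$ orders. Suppose that all the resulting polynomials are identities of $A$. Let $\phi^+$ arise from $\phi$ by multiplying each output by a new variable on either side. Every polynomial $\psi\circ(\phi^+\otimes\id)$ is a consequence of those identities, so $\phi^+\in\cI_A$. As $S$ is subordinate and unital, $\phi(S)=0$. Hence $b_n\le r!\,c_{n+r+1}(A)$, which completes the proof.
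\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm:main}
The limit $\exp(A)$ exists. It equals the maximum of $\FPdim S$ over all semisimple algebras $S$ subordinate to $A$.
\end{theorem}

\begin{proof}
Let $\gamma=\limsup c_n(A)^{1/n}$, which is finite by \cite{Re}. By Proposition~\ref{prop:lower}, it suffices to find a semisimple subordinate $S$ with $\FPdim S\ge\gamma$. If $\gamma=0$, take $S=0$. So assume that $\gamma\ge1$. Put
\[
\ell_m=\lceil\gamma^m\rceil,\qquad\alpha_m=\alpha_{m,\ell_m},\qquad b_m=m\ell_m,\qquad j_m=(d_0+1)b_m,
\]
with $d_0$ as in \eqref{eq:Kemer}. By \eqref{eq:Kemer} and Proposition~\ref{prop:covered}, the quotient of $P$ by the identities of $A$ is covered. Since $(\ell_m-1)^{1/m}<\gamma$, Proposition~\ref{prop:upper} shows that no tensor product of the $\alpha_m$ lies in $\cI_A$.

To obtain a large \emph{semisimple} algebra, we replace the $\alpha_m$ by morphisms that do not see the radical. Let $\Sigma_m$ be the finite set of morphisms $\psi\circ(\alpha_m^{\otimes j_m}\otimes\id_c)$, where $c\le j_mb_m$ and $\psi$ is a tuple of at most $b_m$ words.

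\emph{Claim.} For all $M$ and $k$, some tensor product with $k$ factors from each of $\Sigma_1,\dots,\Sigma_M$ lies outside $\cI_A$.

Let $\alpha=\alpha_1\otimes\dots\otimes\alpha_M$, which has $b=\sum_{m\le M}b_m$ outputs. For any $N$, there is a word $\psi$ such that $\psi\circ(\alpha^{\otimes N}\otimes\id)$ is not an identity of $A$. The $u$-th copy of $\alpha$ occupies positions $u_1,\dots,u_b$ in $\psi$. Colour each pair $u<v$ by the relative order of its $2b$ positions. For $N$ large, Ramsey's theorem gives a large monochromatic set of copies.

Split this set into $Mk$ consecutive groups, and assign $k$ groups to each $m\le M$. In a group assigned to $m$, mark the factor $\alpha_m$ in $j_m$ of the copies. For each output $i$ of this factor, take the smallest interval of $\psi$ containing the marked positions $u_i$ of the group.

A position $v_{i'}$ from another group lies on the same side of all these $u_i$, by monochromaticity. So intervals belonging to different groups are disjoint. Within a group, merge overlapping intervals, and regard each maximal unmarked subword of an interval as a single variable. The group then defines a member of $\Sigma_m$. Our non-identity lies in the tensor ideal generated by the tensor product of these $Mk$ morphisms. This proves the claim.

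Each $\Sigma_m$ is finite. So by the pigeonhole principle and a diagonal argument, we can choose $\theta_m\in\Sigma_m$ such that $\{\theta_m\mid m\ge1\}$ is persistent in $\cB/\cI_A$. Theorem~\ref{thm:null} gives a subordinate algebra $X$ in some $\Ver_{p^s}$ with $\theta_m(X)\ne0$ for all $m$. Let $J\subset X$ be a nilpotent ideal such that $S=X/J$ is semisimple. By Lemma~\ref{lem:ad}, $\len X\le d_0$, so $J^{d_0+1}=0$.

Suppose that $\alpha_m(S)=0$. Then the image of $\alpha_m(X)$ lies in the sum of the subobjects $X\otimes\dots\otimes J\otimes\dots\otimes X$. So each term of $\theta_m(X)$ has $j_m$ factors from $J$, distributed over at most $b_m$ words. One word receives at least $d_0+1$ of them, and hence $\theta_m(X)=0$. This is a contradiction.

Thus $\alpha_m(S)\ne0$ for all $m$. By Lemma~\ref{lem:ad},
\[
\gamma^m\le\ad(S^{\otimes m})\le C\,\FPdim(S)^m\quad\text{for all }m,
\]
with $C$ independent of $m$. Hence $\gamma\le\FPdim S$.
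\end{proof}

Together with (V2), this proves Theorem~\ref{thm:A}.

\subsection{Some consequences}

\begin{corollary}
The PI-exponents in characteristic $p$ form a countable well-ordered set of real algebraic integers. In particular, along any descending chain of proper varieties, the exponent is eventually constant.
\end{corollary}

\begin{proof}
The Frobenius--Perron dimension of a simple object of $\Ver_{p^s}$ is a product of numbers $\sin(j\pi/p^i)/\sin(\pi/p^i)$, with $1\le j\le p$ and $j<p^i$ \cite[\S4]{BEO}. These numbers are at least $1$, and for fixed $j$ they increase with $i$. So they form a well-ordered set. The finite sums of finite products from a well-ordered subset of $[1,\infty)$ again form a well-ordered set, by Neumann's lemma \cite{Ne}.
\end{proof}

\begin{remark}
The Verlinde categories cannot be removed from Theorem~\ref{thm:A}. Let $B$ be a simple algebra in $\Ver_{p^s}$ over $\kk$, and let $A$ be the relatively free algebra defined by its multilinear identities. Then $c_n(A)=c_n(B)\le\len(B^{\otimes n})\len(B)$. So $\exp(A)=\FPdim B$ by Lemma~\ref{lem:simple}. For $B=\underline{\End}(T_1)$ and $p^s\ge5$, this is the irrational number $4\cos^2(\pi/p^s)$.
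\end{remark}

\end{document}
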